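\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\ord}{ord}
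\DeclareMathOperator{\Frob}{Frob}

\title[Restricted ramification and Hecke characters]{Galois groups with restricted ramification\\ and $p$-adic Hecke characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Galois group of the maximal extension of a number field unramified outside a single prime, equipped with its ramification filtrations, determines the field functorially. The same method gives the Neukirch--Uchida theorem, with no filtration and no density hypothesis, for the maximal extension unramified outside any infinite set of prime numbers.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Qbar$ be an algebraic closure of $\Q$; all number fields are taken inside $\Qbar$. If $K$ is a number field and $S$ is a set of places of $K$ containing the archimedean ones, we write $K_S$ for the maximal extension of $K$ unramified outside $S$ and $G_{K,S}$ for its Galois group. Let $\Omega_1/K_1$ and $\Omega_2/K_2$ be Galois extensions of number fields $K_1$ and $K_2$, with groups $G_1$ and $G_2$. An isomorphism of profinite groups $\sigma\colon G_1\to G_2$ is \emph{geometric} if there is a field isomorphism $\tau\colon\Omega_1\to\Omega_2$ such that
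\[
\sigma(g)=\tau g\tau^{-1}\quad\text{for all }g\in G_1.
\]
In that case $\tau(K_1)=K_2$.

Let $p$ be a prime number. For a place $w$ of $\Omega_i$ above $p$, let $G_{i,w}$ be its decomposition group and $(G_{i,w}^t)_{t\ge0}$ its ramification filtration in the upper numbering. We say that $\sigma$ is \emph{filtered at $p$} if there is a bijection $w\mapsto w'$ from the places of $\Omega_1$ above $p$ to those of $\Omega_2$ such that
\[
(gw)'=\sigma(g)w'\quad\text{and}\quad\sigma(G_{1,w}^t)=G_{2,w'}^t\qquad(g\in G_1,\ t\ge0).
\]
The first condition implies $\sigma(G_{1,w})=G_{2,w'}$. A geometric isomorphism is filtered at every prime.

The theorem of Neukirch and Uchida \cite{Neu69,Uch76} states that every isomorphism between absolute Galois groups of number fields is geometric; its extension to open homomorphisms, for solvably closed extensions, is the subject of \cite{OAI26}. Over finite fields, Tamagawa \cite{Tam97} showed that the fundamental group of an affine hyperbolic curve already suffices, and one expects the same of the groups $G_{K,S}$. The classical proof does not adapt: it compares decomposition groups at enough primes to apply Chebotarev's theorem, whereas the cohomology of $G_{K,S}$ only detects the primes of $S$. Accordingly, the results of Ivanov \cite{Iva17} and Shimizu \cite{Shi22,Shi23} concern sets of positive density. For finite $S$, Ivanov \cite{Iva14} studies the decomposition groups at $S$ and the numerical invariants that they determine, but does not recover the field. For $p$-adic fields the analogous statement is false \cite{JR79}, and Mochizuki \cite{Moc97} proved that it becomes true for filtered isomorphisms.

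We consider here two questions. Does the filtered group $G_{K,S}$ determine $K$ when only one prime is allowed to ramify? And, without filtrations, can the density hypotheses be replaced by mere infinitude? To state the answers, call a Galois extension $\Omega/K$ \emph{$p$-large} if
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} $\Omega$ contains $\mu_{2p}$ and, for each number field $L\subset\Omega$, the maximal pro-$p$ extension $L(p)$ of $L$ unramified outside $p$ and $\infty$;
\item\label{L2} no decomposition group above $p$ is open in $\Gal(\Omega/K)$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $\sigma\colon G_1\to G_2$ be an isomorphism. Suppose that one of the following holds\textup{:}
\begin{enumerate}[label=\textup{(}\roman*\textup{)}]
\item\label{case:fil} for some prime $p$, both extensions $\Omega_i/K_i$ are $p$-large and $\sigma$ is filtered at $p$\textup{;}
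\item\label{case:inf} $\Omega_i$ is the maximal extension of $K_i$ unramified outside $\infty$ and a set $P_i$ of prime numbers, and $P_1$ is infinite.
\end{enumerate}
Then $\sigma$ is geometric, and the field isomorphism inducing it is unique.
\end{theorem}

\begin{remarks}\leavevmode
\begin{enumerate}[label=\arabic*.]
\item There is no condition on $K_1$, $K_2$ or $p$. Neither Leopoldt's conjecture nor any conjecture on the independence of logarithms is assumed.
\item In case \ref{case:fil} we do not prove that an arbitrary isomorphism is filtered. The unfiltered problem for one ramified prime is therefore not solved here; the theorem shows that it is equivalent to that assertion about the places above $p$.
\item In place of Chebotarev's theorem we use the lower bound of Waldschmidt and Masser for the rank of a matrix of $p$-adic logarithms. Its application to $p$-adic characters of number fields goes back to Henniart \cite{Hen82} and Emsalem \cite{Ems87}. For a square matrix it gives half of the expected rank, which in case \ref{case:fil} is exactly what the units allow. One completely split place above $p$ is then enough to obtain a strict inequality.
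\end{enumerate}
\end{remarks}

Case \ref{case:fil} applies to the fundamental group of $\operatorname{Spec}\OO_K[1/p]$, and gives the global counterpart of Mochizuki's theorem.

\begin{corollary}\label{cor}
Let $S_1$, $S_2$, $S$ be sets of places of $K_1$, $K_2$, $\Q$, finite or not, which contain the places above $p$ and $\infty$.
\begin{enumerate}[label=\textup{(}\alph*\textup{)}]
\item An isomorphism $G_{K_1,S_1}\to G_{K_2,S_2}$ is geometric if and only if it is filtered at $p$. The same holds for the maximal prosolvable quotients.
\item An automorphism of $G_{\Q,S}$ which fixes pointwise one decomposition group above $p$ is inner.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Omega/K$ be one of the extensions in (a). Condition \ref{L1} is clear. The field $\Omega$ contains the Hilbert class field $F$ of $\Q(\mu_{p^m})$. The prime of $\Q(\mu_{p^m})$ above $p$ is principal, so $F$ has $h_m$ places above $p$, all of the same degree, where $h_m$ is the class number. The local degrees of $KF$ over $\Q_p$ are thus at most $[KF:\Q]/h_m$, and the decomposition groups above $p$ in $\Gal(KF/K)$ have index at least $h_m/[K:\Q]$. Since $h_m\to\infty$, condition \ref{L2} holds, and (a) follows from the theorem.

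If $\sigma$ is the identity on the decomposition group of $w$, the bijection $gw\mapsto\sigma(g)w$ shows that $\sigma$ is filtered at $p$. It is then induced by an automorphism of $\Q_S$, that is, by an element of $G_{\Q,S}$.
\end{proof}

Section~\ref{sec:hecke} collects what we need about $p$-adic Hecke characters and proves a rank estimate (Proposition~\ref{prop:rank}). Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:proof}. We give two examples in Section~\ref{sec:ex}.

\section{A proposition on $p$-adic Hecke characters}\label{sec:hecke}

Fix a prime $p$ and an embedding $\Qbar\subset\Qbar_p$. We use the following notation, where $L$ is a number field:

$\Gamma=\Gal(\Qbar/\Q)$ and $\Gamma_L=\Gal(\Qbar/L)$;

$E_L=\OO_L^\times$, and $r_2(L)$ is the number of complex places of $L$;

$\log$ is the $p$-adic logarithm, normalized by $\log p=0$; its kernel on $\Qbar^\times\otimes\Q$ is the line $p^{\Q}$;

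$\rec\colon(L\otimes\Q_p)^\times\to\Gamma_L^{\mathrm{ab}}$ is the product of the local reciprocity maps above $p$;

$H(L)$ is the space of continuous homomorphisms $\Gamma_L\to\Q_p$.

\subsection{}\label{ss:cft}
The elements of $H(L)$ are the additive $p$-adic Hecke characters of $L$. They are unramified outside $p$. The \emph{type} of $\psi\in H(L)$ is the element $\xi_\psi\in L\otimes\Q_p$ defined by
\[
\psi(\rec u)=\Tr(\xi_\psi\log u)\quad\text{for all }u\in(\OO_L\otimes\Z_p)^\times.
\]
By class field theory, $\psi\mapsto\xi_\psi$ is an isomorphism
\begin{equation}\label{eq:type}
H(L)\xrightarrow{\ \sim\ }(\log E_L)^\perp\subset L\otimes\Q_p,
\end{equation}
the orthogonal being taken for the trace form. It commutes with the automorphisms of $L$, and it shows that $\dim H(L)\ge r_2(L)+1$. The reciprocity law reads
\begin{equation}\label{eq:rec}
\psi(\rec x)+\sum_{v\nmid p\infty}\ord_v(x)\,\psi(\Frob_v)=0\qquad(x\in L^\times).
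\end{equation}

\subsection{}
Restriction to an open subgroup is injective on $H(L)$. The union of all the spaces $H(L)$ carries an action of $\Gamma$, given by $(\gamma\psi)(g)=\psi(\gamma^{-1}g\gamma)$, and $H(L)$ is its subspace of $\Gamma_L$-invariants. We call $\psi\in H(L)$ \emph{primitive} if $\psi\ne0$ and the stabilizer in $\Gamma$ of the line $\Q_p\psi$ is $\Gamma_L$. Put $\delta=1/(4p^4)$.

\begin{lemma}\label{lem:prim}
Let $L$ be a number field of degree $n$ containing $\mu_{2p}$ and a root $\varpi$ of $X^{p^2}-p$. The non-primitive elements of $H(L)$ lie in a finite union of subspaces of codimension at least $\delta n$.
\end{lemma}

\begin{proof}
A non-primitive element lies in the eigenspace $H(F,\varepsilon)\subset H(L)$ attached to a proper subfield $F$ of $L$ and a character $\varepsilon\colon\Gamma_F\to\Q_p^\times$ trivial on $\Gamma_L$. There are finitely many such pairs.

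Let $N$ be the Galois closure of $L$ over $\Q$ and $c\in\Gal(N/\Q)$ a complex conjugation. The representation $N\otimes\Q_p$ of $\Gal(N/\Q)$ is the regular one, and $E_N\otimes\Q_p$ embeds in $\Ind_{\langle c\rangle}1$. By \eqref{eq:type} and semisimplicity, $H(N)$ contains a subrepresentation $J\simeq\Ind_{\langle c\rangle}\mathrm{sgn}$. It suffices to bound from below the codimension of $J\cap H(F,\varepsilon)$ in $J^{\Gamma_L}$. We have
\[
\dim J^{\Gamma_L}=n/2,\qquad\dim J^{\Gamma_F}=r_2(F),\qquad\dim\bigl(J\cap H(F,\varepsilon)\bigr)\le[F:\Q].
\]
So the codimension is at least $n/6$ if $[L:F]\ge3$, and at least $n/4$ if $[L:F]=2$ and $\varepsilon=1$.

If $[L:F]=2$ and $\varepsilon\ne1$, it equals $r_2(F)$. Let $\gamma$ generate $\Gal(L/F)$. An embedding $\lambda\colon L\to\C$ is real on $F$ if and only if $\overline\lambda=\lambda\gamma$. The equality $\overline{\lambda(\varpi)}=\lambda(\gamma\varpi)$ cannot hold for all $\lambda$: choosing $\lambda(\varpi)$ real would give $\gamma\varpi=\varpi$, and then all conjugates of $\varpi$ would be real. This equality only depends on the restriction of $\lambda$ to $\Q(\varpi,\gamma\varpi)$, a field of degree at most $p^4$. Hence it fails for at least $n/p^4$ embeddings, and $r_2(F)\ge n/(4p^4)$.
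\end{proof}

\subsection{}
The transcendence result that we use is the following; see \cite{Wal81}, and \cite{Das23} for an exposition which includes the $p$-adic case.

\begin{theorem}[Waldschmidt, Masser]\label{thm:WM}
Let $X$ and $\Lambda$ be $\Q$-vector spaces of finite dimensions $d,\ell\ge1$, and let $b\colon X\times\Lambda\to\log(\Qbar^\times)$ be a bilinear map such that $b(m,x)\ne0$ whenever $m\ne0$ and $x\ne0$. Then the matrix of $b$ has rank at least $d\ell/(d+\ell)$ over $\Qbar_p$.
\end{theorem}

\subsection{}\label{ss:layers}
For $i=1,2$, let $L_i$ be a number field and $\psi_i\in H(L_i)$ a character with image $\Z_p$. Given $k\ge1$, let $M_i/L_i$ be the extension cut out by $\psi_i$ modulo $p^k$. We identify both Galois groups with $\Delta=\Z/p^k\Z$. For a $\Q[\Delta]$-module $A$, let $A^\circ$ be the direct summand on which $\Delta$ acts through faithful characters. Put
\[
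X_i=\Q[\Hom(M_i,\Qbar)]^\circ,\qquad A_i=(M_i^\times\otimes\Q)^\circ .
\]
The group $\Gamma$ acts on $X_i$ by composition. For $m=\sum m_\lambda\lambda\in\Q[\Hom(M_i,\Qbar)]$ and $x\in M_i^\times\otimes\Q$, put
\[
\langle m,x\rangle=\sum_\lambda m_\lambda\log\lambda(x).
\]
This pairing is $\Delta$-invariant. If $L_i$ is totally imaginary of degree $n_i$, then $\Delta$ permutes freely the embeddings and the archimedean places of $M_i$, so that
\begin{equation}\label{eq:dims}
\dim X_i=n_i\varphi(p^k),\qquad\dim(E_{M_i}\otimes\Q)^\circ=\tfrac12n_i\varphi(p^k).
\end{equation}
Call a subspace of $X_1\oplus X_2$ or of $A_1\oplus A_2$ \emph{transverse} if both projections are injective on it.

\begin{proposition}\label{prop:rank}
Suppose that $\psi_1$ and $\psi_2$ are primitive and that the lines $\Q_p\psi_1$ and $\Q_p\psi_2$ are not conjugate under $\Gamma$. Then the following holds for all large $k$. Let $X\subset X_1\oplus X_2$ and $\Lambda\subset A_1\oplus A_2$ be subspaces of finite dimensions $d,\ell\ge1$, at least one of which is transverse. Then the pairing
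\[
b\bigl((m_1,m_2),(x_1,x_2)\bigr)=\langle m_1,x_1\rangle-\langle m_2,x_2\rangle
\]
on $X\times\Lambda$ has rank at least $d\ell/(d+\ell)$.
\end{proposition}

\begin{proof}
We first show that, for large $k$, the $\Q[\Gamma]$-modules $X_1$ and $X_2$ are simple and not isomorphic. Let $\zeta$ be a root of unity of order $p^k$. Then $X_i\simeq\Ind_{\Gamma_{L_i}}^\Gamma V_i$, where $V_i=\Q(\zeta)$ and $g$ acts by $\zeta^{\psi_i(g)}$. Mackey's formula gives
\[
\Hom_\Gamma(X_i,X_j)=\bigoplus_{\gamma\in\Gamma_{L_j}\backslash\Gamma/\Gamma_{L_i}}\Hom_{\Gamma_{\gamma L_i}\cap\Gamma_{L_j}}(\gamma V_i,V_j).
\]
Let $N$ be a finite Galois extension of $\Q$ containing $L_1L_2$. If the term indexed by $\gamma$ is non-zero, then $\gamma\psi_i\equiv a\psi_j\pmod{p^k}$ on $\Gamma_N$ for some $a\in\Z_p^\times$. If this happens for infinitely many $k$, compactness gives $\gamma\psi_i\in\Z_p^\times\psi_j$. By hypothesis this forces $i=j$ and $\gamma\in\Gamma_{L_i}$. Thus for large $k$ we have $\Hom_\Gamma(X_1,X_2)=0$, and $\End_\Gamma(X_i)=\Q(\zeta)$ is a field. As the $X_i$ are semisimple, the claim follows.

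Next, if $x\in A_i$ is orthogonal to $X_i$, then $x=0$. Indeed, by $\Delta$-invariance $x$ is orthogonal to all of $\Q[\Hom(M_i,\Qbar)]$. So $x$ lies in $p^\Q$, on which $\Delta$ acts trivially.

Now fix $x=(x_1,x_2)\in A_1\oplus A_2$. The relation $b(m,x)=0$ says that
\[
\prod_\lambda\lambda(x_1)^{m_{1,\lambda}}\prod_\lambda\lambda(x_2)^{-m_{2,\lambda}}\in p^{\Q}
\]
in $\Qbar^\times\otimes\Q$. Its solutions $m$ therefore form a $\Gamma$-submodule of $X_1\oplus X_2$. If this submodule contains an element with $m_i\ne0$, it contains $X_i$, and then $x_i=0$. Hence $b(m,x)=0$ implies that, for each $i$, either $m_i=0$ or $x_i=0$. For $m\in X$ and $x\in\Lambda$, transversality gives $m=0$ or $x=0$. We conclude by Theorem~\ref{thm:WM}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We keep the notation of Theorem~\ref{thm:main}. In case \ref{case:inf}, a prime $p$ belongs to $P_i$ if and only if $\Z_p$ is a quotient of $G_i$. So $P_1=P_2$; we call this set $P$ and fix $p\in P$. In both cases, then, $\Omega_1$ and $\Omega_2$ satisfy \ref{L1}.

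If $L_1\subset\Omega_1$ is a finite extension of $K_1$, we always write $L_2$ for the fixed field of $\sigma(\Gal(\Omega_1/L_1))$. By \ref{L1}, every element of $H(L_i)$ factors through $\Gal(\Omega_i/L_i)$. We thus get an isomorphism
\[
s\colon H(L_1)\to H(L_2),\qquad s\psi=\psi\circ\sigma^{-1},
\]
with $s(g\psi)=\sigma(g)s\psi$ for all $g\in G_1$.

\subsection{Local study above $p$}\label{ss:localp}
In this paragraph we are in case \ref{case:fil}. Let $\Omega/K$ be $p$-large. By \ref{L2}, as $L$ runs through the finite Galois subextensions of $\Omega/K$,
\begin{equation}\label{eq:small}
\max_{v\mid p}\ [L_v:\Q_p]/[L:\Q]\longrightarrow0 .
\end{equation}
We need the following theorem; see \cite{Kuz75} or \cite[Chapter~X, \S8]{NSW08}.

\begin{theorem}[Kuz'min]\label{thm:kuzmin}
Let $L$ be a number field containing $\mu_{2p}$ and $v$ a place of $L$ above $p$. If the decomposition group of $v$ is not open in $\Gal(L(p)/L)$, then it is the Galois group of the maximal pro-$p$ extension of $L_v$.
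\end{theorem}

The hypothesis holds as soon as $[L_v:\Q_p]\le n/3$, where $n=[L:\Q]$. Indeed, the abelianization of the decomposition group then has $\Z_p$-rank at most $n/3+1$, while $\dim H(L)\ge n/2+1$. For a place $w$ of $\Omega$ above $p$, let $\Omega_w$ be the union of the completions at $w$ of the number fields contained in $\Omega$. By \eqref{eq:small}, $\Omega_w$ contains the maximal pro-$p$ extension of each of its subfields finite over $\Q_p$.

We do not know that $\Omega_w$ is algebraically closed, so we cannot quote \cite{Moc97}. The next proof adapts Mochizuki's argument.

\begin{proposition}\label{prop:local}
For each place $w$ of $\Omega_1$ above $p$, there is a unique $\Q_p$-linear field isomorphism $\iota_w\colon\Omega_{1,w}\to\Omega_{2,w'}$ which induces $\sigma\colon G_{1,w}\to G_{2,w'}$.
\end{proposition}

\begin{proof}
Let $l_1\subset\Omega_{1,w}$ and $l_2\subset\Omega_{2,w'}$ be the fixed fields of corresponding open normal subgroups $U_1\subset G_{1,w}$ and $U_2\subset G_{2,w'}$. On a finite quotient the upper and lower numberings determine each other, and the lower numbering passes to subgroups. So $\sigma\colon U_1\to U_2$ respects the upper filtrations relative to $l_1$ and $l_2$.

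By what precedes and local class field theory, the maximal abelian pro-$p$ quotient of $U_i$ is the pro-$p$ completion of $l_i^\times$. For integers $t\ge1$, the $t$-th ramification group has image $1+\mm_{l_i}^t$ in it. Taking logarithms, we obtain from $\sigma$ a $\Q_p$-linear bijection $\alpha\colon l_1\to l_2$ which maps $\mm_{l_1}^t$ onto $\mm_{l_2}^t$ for large $t$. Since $\alpha$ commutes with multiplication by $p$, the two fields have the same absolute ramification index and $\alpha$ is an isometry. Transfer corresponds to inclusion of fields, and conjugation to the Galois action. Hence these maps glue to an isometry $\alpha\colon\Omega_{1,w}\to\Omega_{2,w'}$ with $\alpha g=\sigma(g)\alpha$. It extends to the completions $C_1$ and $C_2$ of these fields.

For $\xi\in l_i$, choose a continuous homomorphism $\phi_\xi\colon U_i\to\Q_p$ with $\phi_\xi(\rec u)=\Tr(\xi\log u)$ for all units $u$. It is unique up to an unramified homomorphism. For $a,a',\xi,\xi'\in l_i$, we claim that
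\begin{equation}\label{eq:tate}
a\phi_\xi-a'\phi_{\xi'}\text{ is a coboundary in }C_i\iff a\xi=a'\xi'.
\end{equation}
By the Ax--Sen--Tate theorem we may replace $C_i$ by $\C_p$ and $U_i$ by the absolute Galois group of $l_i$. We may also restrict to an open subgroup. Up to sign and an unramified term, $\phi_\xi=\sum_\lambda\lambda(\xi)\log(\lambda\circ\chi_{\mathrm{LT}})$, where $\chi_{\mathrm{LT}}$ is a Lubin--Tate character of $l_i$ and $\lambda$ runs through the embeddings of $l_i$ in $\C_p$. By Tate's theorems (\cite[\S3.3]{Tat67}, \cite[Chapter~III, Appendix]{Ser68}), unramified homomorphisms are coboundaries in $\C_p$, and $\log(\lambda\circ\chi_{\mathrm{LT}})$ is a coboundary exactly when $\lambda$ is not the inclusion. This proves \eqref{eq:tate}.

Define a bijection $\beta\colon l_1\to l_2$ by $\phi_\xi\circ\sigma^{-1}=\phi_{\beta(\xi)}$, up to an unramified term. Applying $\alpha$ to the coboundary $a\phi_\xi-a\xi\,\phi_1$ and using \eqref{eq:tate} again, we get
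\[
\alpha(a)\beta(\xi)=\alpha(a\xi)\beta(1).
\]
Comparison with the case $a=1$ gives $\alpha(a)\alpha(\xi)=\alpha(1)\alpha(a\xi)$. Thus $\iota_w=\alpha(1)^{-1}\alpha$ is a field isomorphism. It induces $\sigma$, because $\alpha(1)$ is fixed by $G_{2,w'}$. Finally, any isomorphism $\iota$ as in the statement satisfies $\sigma\circ\rec=\rec\circ\iota$ by functoriality of the reciprocity map, and so equals $\alpha$.
\end{proof}

By uniqueness, $\iota_{gw}=\sigma(g)\iota_wg^{-1}$ for $g\in G_1$. For every finite extension $M_1\subset\Omega_1$ of $K_1$, the $\iota_w$ therefore define an isomorphism of $\Q_p$-algebras $\iota\colon M_1\otimes\Q_p\to M_2\otimes\Q_p$. It is equivariant, via $\sigma$, for the $K_1$-automorphisms of $M_1$, and
\begin{equation}\label{eq:iota}
(s\eta)(\rec\iota(y))=\eta(\rec y)\qquad\bigl(\eta\in H(M_1),\ y\in(M_1\otimes\Q_p)^\times\bigr).
\end{equation}

\subsection{Local study away from $p$}\label{ss:localq}
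In this paragraph we are in case \ref{case:inf}. Chenevier and Clozel \cite{CC09} proved that $\Gal(\Qbar_q/\Q_q)\to G_{\Q,S}$ is injective whenever $S$ contains $q$, $\infty$ and another prime. The decomposition groups of $G_i$ above $P$ are therefore full local Galois groups. Let $\chi_i\colon G_i\to\Z_p^\times$ be the cyclotomic character.

The second half of the following proof is Neukirch's argument \cite{Neu69}. As in \cite{Iva14}, knowledge of the cyclotomic character removes the contribution of the class group.

\begin{lemma}\label{lem:corr}
For infinitely many $q\in P\setminus\{p\}$, there are places $w$ of $\Omega_1$ and $w'$ of $\Omega_2$, both above $q$, such that $\sigma(G_{1,w})\subset G_{2,w'}$ and $\chi_2\circ\sigma=\chi_1$ on $G_{1,w}$.
\end{lemma}

\begin{proof}
Put $\theta=\chi_2\circ\sigma$; like any character with values in $\Z_p^\times$, it is ramified at finitely many places. The Kummer classes of the primes of $P$ are linearly independent in $H^1(G_2,\Q_p(1))$. So $H^1(G_1,\Q_p(\theta))$ has infinite dimension. The classes unramified outside a given finite set form a finite-dimensional space. Hence, for infinitely many $q\in P\setminus\{p\}$, there is a place $w\mid q$ at which $\theta$ is unramified and some class is ramified. This class restricts to a non-zero $G_{1,w}$-equivariant homomorphism from the inertia group to $\Q_p(\theta)$. It follows that $\theta=\chi_1$ on $G_{1,w}$.

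Fix such a $w$ and put $D=\sigma(G_{1,w})$. Let $D_0\subset D$ be an open subgroup fixing $\mu_{2p}$, with fixed field $F\subset\Omega_2$. Since $\theta=\chi_1$ on $G_{1,w}$, local class field theory gives
\begin{equation}\label{eq:H2}
H^2(D_0,\mu_p)\simeq\Z/p\Z,\qquad H^2(D_0,\mu_{p^\infty})\simeq\Q_p/\Z_p.
\end{equation}
For a number field $L$ with $K_2(\mu_{2p})\subset L\subset F$, Kummer theory and \cite[(8.3.11)]{NSW08} give an exact sequence
\[
0\to\Cl_P(L)/p^m\to H^2(\Gal(\Omega_2/L),\mu_{p^m})\to\bigoplus_{v\mid P}\Br(L_v)[p^m]\to\Z/p^m\Z,
\]
where $\Cl_P(L)$ is the class group of the ring of $P$-integers and the last map is the sum of the invariants. The group $\Cl_P(L)$ is finite, so $H^2(\Gal(\Omega_2/L),\mu_{p^\infty})$ injects into $\bigoplus\Br(L_v)$. Moreover $H^2(\Gal(\Omega_2/L),\mu_p)$ surjects onto any finite sum of groups $\Br(L_v)[p]$.

Call a place $u$ of $\Omega_2$ above $P$ \emph{special} if $\Br(F_u)[p]\ne0$. This means that $p^\infty$ does not divide the local degree of $F$ at $u$, and does not depend on $D_0$. A non-zero class in $H^2(D_0,\mu_{p^\infty})$ comes from some $L$. Over each larger number field inside $F$, it is non-zero at a finite non-empty set of places. The inverse limit of these sets is non-empty, so a special place exists. If there were two, we could choose $D_0$ so small that they differ on $F$. Then $H^2(D_0,\mu_p)$ would surject onto $(\Z/p\Z)^2$, contrary to \eqref{eq:H2}.

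So there is a unique special place $w'$, and $D$ fixes it. Finally, $D$ contains a non-abelian free pro-$q$ group, whereas the pro-$q$ subgroups of $G_{2,w'}$ are metabelian unless $w'\mid q$.
\end{proof}

Let $w,w'$ be as in the lemma, $M_1\subset\Omega_1$ a finite extension of $K_1$, and $\eta\in H(M_1)$. On the decomposition group of $w'$ over $M_2$, the character $s\eta$ is unramified, hence a multiple of $\log\chi_2$. On that of $w$ over $M_1$, the character $\eta$ is then the same multiple of $\log\chi_1$. If $f$ and $f'$ are the absolute residue degrees of $M_1$ at $w$ and of $M_2$ at $w'$, we obtain
\begin{equation}\label{eq:frob}
\frac1f\,\eta(\Frob_w)=\frac1{f'}\,(s\eta)(\Frob_{w'}).
\end{equation}

\subsection{}
We return to the general case and combine the local information with Proposition~\ref{prop:rank}.

\begin{proposition}\label{prop:B}
Let $L_1\subset\Omega_1$ be a sufficiently large finite Galois extension of $K_1$, and let $n$ be the smaller of the degrees of $L_1$ and $L_2$. There is a subspace $B\subset H(L_1)$ of codimension less than $\delta n/2$ with the following property\textup{:} if $\psi\in B$ and both $\psi$ and $s\psi$ are primitive, then the lines $\Q_p\psi$ and $\Q_p\,s\psi$ are conjugate under $\Gamma$.
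\end{proposition}

\begin{proof}
We may assume that $L_1$ and $L_2$ are totally imaginary. In each case we define $B$ and suppose that some $\psi\in B$ contradicts the statement. We scale $\psi$ so that its image is $\Z_p$, and use the notation of \S\ref{ss:layers} for $\psi_1=\psi$ and $\psi_2=s\psi$, with $k$ so large that Proposition~\ref{prop:rank} applies. The fields $M_1$ and $M_2$ then correspond under $\sigma$, compatibly with the action of $\Delta$.

\smallskip\noindent\textbf{Case \ref{case:fil}.}
By \S\ref{ss:localp}, both $L_i$ have degree $n$. Fix a place $v$ of $L_1$ above $p$, and let $B$ consist of the characters vanishing on its decomposition group. The codimension of $B$ is at most $[L_{1,v}:\Q_p]+1$. By \eqref{eq:small} this is less than $\delta n/2$ for large $L_1$. Note that $v$ splits completely in $M_1$.

The map $\lambda\mapsto\lambda\circ\iota$ on embeddings into $\Qbar_p$ induces an isomorphism of $\Q[\Delta]$-modules $\iota^*\colon X_2\to X_1$. The subspace
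\[
X=\{(\iota^*m,m):m\in X_2\}
\]
is transverse, of dimension $d=n\varphi(p^k)$. Let $\Lambda_0$ be the group of pairs
\[
(x_1,x_2)\in\OO_{M_1}[1/p]^\times\times\OO_{M_2}[1/p]^\times\quad\text{with}\quad\iota(x_1)/x_2\in(\OO_{M_2}\otimes\Z_p)^\times,
\]
and put $\Lambda=(\Lambda_0\otimes\Q)^\circ$. If $\Sigma$ is the set of places of $M_1$ above $p$, the finiteness of the class groups gives an exact sequence
\[
0\to(E_{M_1}\otimes\Q)^\circ\oplus(E_{M_2}\otimes\Q)^\circ\to\Lambda\to\Q[\Sigma]^\circ\to0 .
\]
The term on the left has dimension $d$ by \eqref{eq:dims}. The term on the right is non-zero, because $\Delta$ acts freely on the places above $v$. So $\ell=\dim\Lambda>d$, and Proposition~\ref{prop:rank} shows that $b$ has rank greater than $d/2$ on $X\times\Lambda$.

On the other hand, let $(x_1,x_2)\in\Lambda_0$ and $y=\iota(x_1)/x_2$. For every $\eta\in H(M_1)$, formulas \eqref{eq:iota} and \eqref{eq:rec} give
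\[
(s\eta)(\rec y)=\eta(\rec x_1)-(s\eta)(\rec x_2)=0.
\]
By \eqref{eq:type}, $\log y$ lies in the $\Q_p$-span of $\log E_{M_2}$. The map $(x_1,x_2)\mapsto\log y$ is $\Delta$-equivariant, so it sends $\Lambda$ into the $\Q_p$-span of the logarithms of $(E_{M_2}\otimes\Q)^\circ$. This span has dimension at most $d/2$. Since
\[
b\bigl((\iota^*m,m),(x_1,x_2)\bigr)=\sum_\lambda m_\lambda\,\lambda(\log y),
\]
the rank of $b$ is at most $d/2$, a contradiction.

\smallskip\noindent\textbf{Case \ref{case:inf}.}
Choose pairs $(w_j,w_j')_{j\ge1}$ as in Lemma~\ref{lem:corr}, with distinct residue characteristics. The linear forms $\psi\mapsto\psi(\Frob_{w_j})$ on $H(L_1)$ are integral on the lattice $\Hom(\Gamma_{L_1},\Z_p)$. After passing to a subsequence, they converge. Let $B$ be the kernel of the limit. Its codimension is at most $1$, hence less than $\delta n/2$ for large $L_1$.

For our $\psi\in B$ we have $\psi(\Frob_{w_j})\to0$. The residue degrees of $L_1$ and $L_2$ are bounded, so \eqref{eq:frob} gives $(s\psi)(\Frob_{w_j'})\to0$ as well. Discarding finitely many $j$, we may assume that $M_1/L_1$ splits completely at all the $w_j$, and $M_2/L_2$ at all the $w'_j$.

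Let $\mathfrak q_{1,j}$ and $\mathfrak q_{2,j}$ be the primes of $M_1$ and $M_2$ below $w_j$ and $w_j'$, and $f_{1,j}$, $f_{2,j}$ their absolute residue degrees. Choose an element of $M_i^\times\otimes\Q$ with divisor $f_{i,j}^{-1}\mathfrak q_{i,j}$, and let $x_{i,j}$ be its projection to $A_i$. For fixed $i$, the divisors of the $x_{i,j}$ are non-zero, by complete splitting, and have disjoint supports. So the span $\Lambda$ of the pairs $(x_{1,j},x_{2,j})$ with $j\le\ell$ is transverse, of dimension $\ell$. Take $X=X_1\oplus X_2$, of dimension $d$, and $\ell>d(d-1)$. Then $d\ell/(d+\ell)>d-1$, so $b$ has rank $d$ by Proposition~\ref{prop:rank}.

By \eqref{eq:type} and \eqref{eq:dims}, there is a non-zero $\eta_1\in H(M_1)^\circ$. Put $\eta_2=s\eta_1\in H(M_2)^\circ$ and
\[
m_i=\sum_\lambda\lambda(\xi_{\eta_i})\,\lambda\in X_i\otimes\Qbar_p,
\]
so that $m_i\neq0$. By \eqref{eq:rec}, we have $\langle m_i,x_{i,j}\rangle=-f_{i,j}^{-1}\eta_i(\Frob_{\mathfrak q_{i,j}})$. By \eqref{eq:frob}, this is independent of $i$. Thus $(m_1,m_2)$ is orthogonal to $\Lambda$, and $b$ has rank less than $d$, a contradiction.
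\end{proof}

\subsection{Proof of the main theorem}
Take $L_1$ and $B$ as in Proposition~\ref{prop:B}, with $L_1$ so large that Lemma~\ref{lem:prim} applies to both $L_1$ and $L_2$. For $\gamma\in\Gamma/\Gamma_{L_1}$, let $Z_\gamma$ be the set of $\psi\in B$ such that $s\psi$ and $\gamma\psi$ are linearly dependent. It is Zariski closed in $B$. By Lemma~\ref{lem:prim}, the $\psi\in B$ for which $\psi$ or $s\psi$ is not primitive lie in finitely many proper subspaces of $B$. By Proposition~\ref{prop:B}, these subspaces and the finitely many $Z_\gamma$ cover $B$. A vector space over an infinite field is not a finite union of proper Zariski closed subsets. So there is $\gamma\in\Gamma$ such that
\begin{equation}\label{eq:lines}
\Q_p\,s\psi=\Q_p\,\gamma\psi\quad\text{for all }\psi\in B.
\end{equation}
Choose $\psi\in B$ with $\psi$ and $s\psi$ primitive. Comparing stabilizers in \eqref{eq:lines} gives $\gamma(L_1)=L_2$.

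Let $g\in G_1$. The subspace $B\cap g^{-1}B$ has codimension less than $\delta n$, so it contains a primitive character $\psi$. Applying \eqref{eq:lines} to $\psi$ and to $g\psi$, we find
\[
\Q_p\,\sigma(g)\gamma\psi=\Q_p\,\sigma(g)s\psi=\Q_p\,s(g\psi)=\Q_p\,\gamma g\psi .
\]
As $\psi$ is primitive, $\sigma(g)\gamma$ and $\gamma g$ agree on $L_1$.

Let $\mathcal T(L_1)$ be the set of field isomorphisms $\tau\colon L_1\to L_2$ such that $\tau g=\sigma(g)\tau$ for all $g\in G_1$. We have shown that this finite set is non-empty for large $L_1$. If $L_1\subset L_1'$, an element of $\mathcal T(L_1')$ maps $L_1$ onto $L_2$ by equivariance. The sets $\mathcal T(L_1)$ thus form an inverse system. Its limit is non-empty, and any element of the limit is an isomorphism $\Omega_1\to\Omega_2$ inducing $\sigma$.

It remains to prove uniqueness. Let $\tau$ be an automorphism of $\Omega_1$ commuting with $G_1$. It preserves each $L_1$ and acts trivially on $H(L_1)$. For large $L_1$ this space contains a primitive character, so $\tau$ is the identity on $L_1$. Hence $\tau=1$, and Theorem~\ref{thm:main} is proved.\qed

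\section{Examples}\label{sec:ex}

\subsection{}
Case \ref{case:fil} applies to groups much smaller than $G_{K,S}$. Take $p=23$ and let $F$ be the Hilbert class field of $\Q(\sI need to continue the LaTeX from Q(\sqrt{-23}).
```

Section 4 and the bibliography, in full, replacing the interrupted Section 4 above:

```latex
\section{Examples}\label{sec:ex}

\subsection{}
Case \ref{case:fil} applies to groups much smaller than $G_{K,S}$. Take $p=23$ and let $F$ be the Hilbert class field of $\Q(\sqrt{-23})$. It has degree $6$ and three places above $23$, each of local degree $2$. For any number field $K$, put $L=KF(\mu_{23})$ and $\Omega=L(23)$. The extension $\Omega/K$ is Galois and satisfies \ref{L1}. The local degrees of $L$ above $23$ are at most $[L:\Q]/3$, so the rank computation following Theorem~\ref{thm:kuzmin} gives \ref{L2}. The group $\Gal(\Omega/K)$ is finitely generated and has an open pro-$23$ subgroup. Together with its decomposition groups above $23$ and their filtrations, it determines $K$.

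Some hypothesis beyond \ref{L1} is necessary. If $p$ is an odd regular prime and $K=\Q(\mu_p)$, then $\Gal(K(p)/K)$ is a free pro-$p$ group of rank $(p+1)/2$, and so has infinitely many outer automorphisms.

\subsection{}
Let $K_1$ and $K_2$ be non-isomorphic number fields of the same degree. Choose primes $q_1<q_2<\cdots$ which split completely in $K_1K_2$, with $q_{j+1}>2^{q_j}$, and let $P$ be the set of the $q_j$. It has density zero, and the algebras $K_1\otimes\Q_q$ and $K_2\otimes\Q_q$ are isomorphic for every $q\in P$. By case \ref{case:inf}, the Galois groups of the maximal extensions of $K_1$ and $K_2$ unramified outside $P\cup\{\infty\}$ are nevertheless not isomorphic. Likewise, every automorphism of $G_{\Q,P\cup\{\infty\}}$ is inner.

\end{document}
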